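# Capillary Waves in the Widom–Rowlinson Fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the interface between the two phases of the Widom–Rowlinson model in $\mathbb R^3$. For every sufficiently large activity we prove that its height, in infinite volume, scales to the Gaussian free field, and that the stiffness of this field is exactly the thermodynamic surface tension $\sigma$. In particular, the squared width of the interface in a window of side $R$ is asymptotic to $\log R/(2\pi\sigma)$, as predicted by capillary wave theory. Overhangs and bubbles in the bulk are retained. The proof rests on the invariance of the Poisson process under volume-preserving maps.

## 1. Introduction

We have two aims. The first is to derive the Gaussian behaviour of a phase boundary, with the correct constant, from a system of particles in three-dimensional space. The second is to show that Euclidean symmetry can do the work otherwise done by convexity or by a renormalisation group analysis.

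Capillary wave theory [BLS65] assigns to an interface of height $\varphi$ the free energy $\sigma\int\sqrt{1+|\nabla\varphi|^2}$. It predicts that the long waves form a Gaussian free field with energy $\frac\sigma2\int|\nabla\varphi|^2$.

Most rigorous work concerns gradient models, in which the interface is a graph by definition and the bulk is absent. For uniformly convex potentials the surface tension was studied in [FS97] and the scaling limit in [NS97]. Adams, Kotecký and Müller [AKM16] proved strict convexity of the surface tension for non-convex potentials at low temperature and small tilt. Scaling limits for non-convex potentials were obtained in [ABKM19] and [BCS26].

For lattice systems with two phases, horizontal interfaces are rigid at low temperature [Dob72, BLPO79]. The result closest to ours is that of Laslier and Lubetzky [LL26], who prove convergence of tilted low-temperature Ising interfaces to the Gaussian free field.

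In the continuum, the standard example of phase coexistence is the Widom–Rowlinson model [WR70, Ru71, CCK95]. Fluctuations of its two-dimensional critical droplet are analysed in [HJKP19], in a low-temperature limit. We know of no earlier scaling limit for the interface of a three-dimensional continuum particle system. Here we prove one at fixed activity and identify its constant.

Several ingredients are classical. We use contours as in [Ru71, Dob72] and the cluster expansion of [KP86]. Deforming particle configurations is familiar from theorems of Mermin–Wagner type [Ri06]. The relations between surface stress, surface tension and long waves go back, at the level of physics, to [KB49, TZ72]. Our flatness estimate follows the spirit of the regularity theory of De Giorgi [DG61] and Allard [Al72].

Section 2 states the result and Section 3 outlines the argument. Section 4 formulates the main steps and deduces the theorem from them. They are proved in Sections 5–8, with one geometric lemma deferred to the Appendix.

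## 2. Setting and Results

### 2.1. Setup

Let $L$ be a power of 2, $\mathbb T=(\mathbb R/L\mathbb Z)^2$ and $H=L^3$. Points of $\mathbb T\times\mathbb R$ are written $y=(y',y_3)$. Let $A$ and $B$ be independent Poisson processes of intensity $z$ on $\{y_3\le H\}$ and $\{y_3\ge-H\}$, respectively. They are *admissible* if $|p-q|>1$ for all $p\in A$, $q\in B$. Let $S$ be the union of the closed unit balls centred at the points of $A$.

Divide space into cubic *cells* of side $1/8$. Two cells are adjacent if they touch. A cell is *full* if it contains an $A$-point or lies below the level $-H-2$, and *void* otherwise. It is *good* if all cells within $\ell^\infty$-distance 4 have the same status, and *bad* otherwise. A *contour* is a connected component of bad cells. It is *large* if its diameter is at least $L/4$, and *small* otherwise. Let $\Gamma$ be the union of the large contours.

For a finite connected set of cells in $\mathbb R^3$, each component of the complement has connected boundary [FV17, Chapter 7]. We may therefore *erase* a small contour, by giving it and everything it encloses the status of its outer boundary. After all small contours are erased, the complement of $\Gamma$ splits into a full part $\Omega^+$ and a void part $\Omega^-$. The lower phase and its height are
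$$\Sigma=\Omega^+\cup(S\cap\Gamma),\qquad \varphi(x)=\int\big(1_\Sigma(x,t)-1_{t<0}\big)\,dt .$$
For $x\in\mathbb Z^2$ let $\varphi_x$ be the average of $\varphi$ over $x+[0,1)^2$.

Let $Z_L^{+-}$ be the probability that $(A,B)$ is admissible and $\Gamma\subset\{|y_3|\le H/2\}$, and let $\mu_L$ be the corresponding conditional law. The second condition keeps the interface away from the lids. Let $Z_L^{++}$ be the probability of admissibility when $A$ lives on the whole cylinder and $B$ on $\{|y_3|\le H\}$.

### 2.2. Main result

For $f\in C_c^\infty(\mathbb R^2)$ put $\langle\varphi,f\rangle_R=R^{-2}\sum_xf(x/R)(\varphi_x-\varphi_0)$.

**Theorem 2.1 (Capillary waves).** *There is $z_0$ such that the following holds for every $z\ge z_0$.*

*(a) The surface tension*
$$\sigma=-\lim_{L\to\infty}L^{-2}\log\big(Z_L^{+-}/Z_L^{++}\big)$$
*exists and is positive. Moreover $\sigma/z\to1$ as $z\to\infty$.*

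*(b) The laws of $(\varphi_x-\varphi_0)_{x\in\mathbb Z^2}$ under $\mu_L$ are tight. Under every limit point, and for every $f\in C_c^\infty(\mathbb R^2)$ with $\int f=0$, the variable $\langle\varphi,f\rangle_R$ converges in law as $R\to\infty$ to a centred Gaussian with variance*
$$-\frac1{2\pi\sigma}\iint f(x)f(x')\log|x-x'|\,dx\,dx' .$$
*The second moments converge as well.*

*(c) Let $\bar\varphi_R$ be the mean of $\varphi_x$ over $\{1,\dots,R\}^2$. Under every limit point,*
$$\mathbb E\Big[R^{-2}\sum_{x\in\{1,\dots,R\}^2}(\varphi_x-\bar\varphi_R)^2\Big]=(1+o(1))\frac{\log R}{2\pi\sigma}.$$

**Remark 2.2.** We do not prove that the limit point is unique, only that all limit points have the same scaling limit. Activities close to the critical one are not covered. $\diamond$

## 3. The Strategy of the Proof

A volume-preserving map $\psi$ does not change a Poisson process. Pulling back by $\psi$ changes only the exclusion rule. Once the bulk is integrated out, the weight of an interface is therefore multiplied by a factor $J$ of mean one.

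We choose $\psi$ to lift a horizontal plane by a function $g$ while keeping its normals normal. Near the plane, $\psi$ is locally a rigid motion, up to a strain of size (height)$\times\nabla^2g$. To first order, $\log J$ is the pairing of this strain with a surface stress. If the stress may be replaced by $\sigma$, then
$$\log J\approx\sigma\int\varphi\,\Delta g-\frac\sigma2\int|\nabla g|^2 ,$$
and $\mathbb EJ=1$ gives the Laplace transform of the Gaussian free field.

Two estimates justify the replacement. First, the height varies by at most $r^{3\eta}$ over a distance $r$, with $\eta$ small. This follows from the same identity, because at large $z$ the interface almost minimises area and its stress is close to $z$ on average. Second, the average of the stress over a square of side $k$ is within $k^{-1/4}$ of $\sigma$. This holds because the effect of a linear map on the surface free energy is known exactly. The product of stress and height is then controlled scale by scale, as in Young's integral [Yo36].

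## 4. Detailed Setting of the Main Steps

The constants $c,C$ do not depend on $z$ or $L$, while $C_z$ may depend on $z$. Dependence on fixed test functions and moment exponents is suppressed. We write $\#X$ for the number of cells in $X$, and $|X|$ for its volume.

### 4.1. Deformed models and the weight of an interface

A *deformation* is a smooth volume-preserving map $\psi$ for which
$$\vartheta_\psi(p,y)=|\psi p-\psi y|-|p-y|$$
has modulus at most $|p-y|/100$. We require that $\psi$ either equals the identity outside $\{|y_3|<H/2\}$, or is linear and preserves the horizontal plane and the vertical axis.

In the *deformed model* the Poisson processes and the cells are unchanged, but admissibility means $|\psi p-\psi q|>1$. The set $S$ is replaced by
$$S_\psi=\{y:|\psi y-\psi p|\le1\text{ for some }p\in A\}.$$

From now on an *interface* is the set $\Gamma$ together with the $A$-points in it. Let $\Pi$ be the Poisson law of these points. Let $n_Q$ be one plus the number of them within distance 3 of the cell $Q$. Let $\nu$ be the outer normal of $\Sigma$, and put $\kappa=e^{-z/512}(1-e^{-z/512})$.

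**Proposition 4.1.** *For large $z$ and interfaces in $\{|y_3|\le H/2\}$ the following holds.*

*(i) We have $Z^{+-}_\psi(d\Gamma)/Z^{++}_\psi=(1+O(e^{-L}))\,w_\psi(d\Gamma)$, where*
$$w_\psi(d\Gamma)=\kappa^{-\#\Gamma}\exp\Big(-z|S_\psi\cap\Gamma|+\sum_Xu_\psi(X,\Gamma)\Big)\Pi(dA).\tag{4.1}$$
*The sum is over connected sets of cells, and $|u_\psi(X,\Gamma)|\le e^{-cz\#X}$. The term $u_\psi(X,\Gamma)$ depends on $\Gamma$ only through its cells within distance 10 of $X$ and their statuses, and vanishes if there are none. For $\psi=\mathrm{id}$ it is invariant under grid translations, and does not depend on the torus if $\operatorname{diam}X<L/8$.*

*(ii) Write $w=w_{\rm id}$. There are linear functionals $\tau_Q$, $Q\in\Gamma$, acting on functions of pairs at unit distance, such that*
$$\Big|\tau_Q(\vartheta)-z\int_{\partial\Sigma\cap Q}\vartheta(y-\nu,y)\Big|\le e^{-cz}\sup e^{-\operatorname{dist}(p,Q)}|\vartheta(p,y)|,\tag{4.2}$$
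$$\Big|\log\frac{dw_\psi}{dw}-\sum_{Q\in\Gamma}\tau_Q(\vartheta_\psi)\Big|\le Cz\sum_{Q\in\Gamma}n_Q^2s_Q^{3/2}.\tag{4.3}$$
*Here $s_Q$ is the supremum of $e^{-\operatorname{dist}(p,Q)}(|\vartheta_\psi|+|\nabla\vartheta_\psi|)$ over $\frac12\le|p-y|\le2$. The difference in (4.2) is a sum over sets $X$ near $Q$, with the same locality, decay and covariance as in (i).*

*(iii) In any deformed model, define contours with a second grid, the image of the first under a map that distorts distances by at most 2%. Given $\Gamma$, a cell at distance $k$ from $\Gamma$ meets such a contour of diameter at least $L/5$ with probability at most $Ce^{-\min(k,L)}$. Given the cells of $\Gamma$ and their statuses, $n_Q>n$ has probability at most $C_ze^{-n}$.*

*The same holds if $L\mathbb Z^2$ is replaced by a nearby sublattice of $(\mathbb Z/8)^2$, and $H$ by any integer in $[L^3,L^4]$.*

Let $\mathsf P$ be the normalisation of $w$ on interfaces in $\{|y_3|\le H/2\}$, with expectation $\mathsf E$. By (i) it suffices to study $\mathsf P$.

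### 4.2. Bending

Put $\bar r=L/128$. Let $D(x,r)=x+[-r,r]^2$ for $r<\bar r$, and $D(x,r)=\mathbb T$ for $r\ge\bar r$. Let $\operatorname{osc}(x,r)$ be the vertical extent of the part of $\Gamma$ over $D(x,r)$.

A *test function of scale $r$ at $x$* is a smooth $g$, supported in $D(x,r)$, with $\int g=0$ and $|\nabla^jg|\le Cr^{-j}$ for $j\le10$. Write $g=\operatorname{div}G$, with $G$ supported in $D(x,r)$ and $|\nabla^jG|\le Cr^{1-j}$. Let $\chi$ be smooth, equal to 1 on $[-10,10]$ and supported in $[-20,20]$. For a height $t$ put $v=y_3-t$ and
$$V=\chi(v/r)\big(G+\tfrac12v^2\nabla g\big),\qquad \xi=(-\partial_3V,\ \operatorname{div}V).$$
The field $\xi$ is divergence free. For large $r$ its time-one flow $\psi^{g,t}$ is a deformation. Let $J_{g,t}=dw_{\psi^{g,t}}/dw$.

For $r<\bar r$ we choose $t$ from the configuration. Consider the large components of the set of bad cells lying outside the cylinder over $D(x,r+10)$. The *reference height* is the lowest height at which one of them touches this cylinder.

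This height exists. The faces between full and void cells in a contour form a closed surface modulo 2. The parity of their number on a vertical line therefore does not depend on the line. The total parity is odd, so some contour meets every vertical line. That contour contains a path from the cylinder to a point at horizontal distance $L/2$ from $x$.

Let $J_g$ be $J_{g,t}$ at the reference height, with $J_g=1$ if $|t|>H/2-2L$.

**Lemma 4.2.** *We have $\mathsf EJ_g=1+O(e^{-L})$. The same holds for $J_{g,t}$ with fixed $|t|\le H/2-2L$.*

*Proof.* The inverse of $\psi=\psi^{g,t}$ preserves the Poisson measures, and maps admissible configurations onto those of the deformed model. It does not change the reference height. It does not change the event $\Gamma\subset\{|y_3|\le H/2\}$ either, since membership in a large contour is decided within distance $L/2$.

So $Z^{++}$ is the same in both models, and so is $Z^{+-}$, with or without the restriction that the reference height equal $t$. Apply Proposition 4.1(i) and sum over $t$. ∎

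Let $E_g=\operatorname{diag}(-\nabla^2g,\Delta g)$, a traceless block-diagonal symmetric matrix. For such a matrix $E$ put $q_E(p,y)=(y-p)\cdot E(y-p)$. Summing over the cells of $\Gamma$ above $x+[0,1)^2$, define the stress and its moment by
$$T_x(E)=\sum_Q\tau_Q(q_E),\qquad M_x(E)=\sum_Q\tau_Q\big((\tfrac{p_3+y_3}2-\varphi_x)q_E\big).$$

**Lemma 4.3.** *Let $g$ have scale $r$ at $x_0$, and let $1\le h\le r$. Suppose that over $D(x_0,2r)$ the interface lies within distance $h$ of the level $t$, has at most $Kr^2$ cells, and satisfies $n_Q\le P$. Then*
$$\log J_{g,t}=\sum_x\Big[T_x(E_g(x))\big(\varphi_x-t+\tfrac12g(x)\big)+M_x(E_g(x))\Big]+O\Big(zK\frac{h^2+P^2h^{3/2}}r\Big).$$

*Proof.* For $|v|\le10r$ we have $\xi=(-v\nabla g,\ g+\frac12v^2\Delta g)$. Its symmetric gradient is $vE_g+O(v^2r^{-3})$. Along the flow, the logarithmic derivative of $|p-y|$ is the mean of this quadratic form over the segment $[p,y]$, evaluated in the direction of the segment.

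Let $p,y$ be within distance $d$ of $(x,t)$, where $1\le d\le r$. Up to time $s\le1$ the segment rises by $sg(x)+O(d/r)$, moves horizontally by $O(d/r)$, and turns by $O(1/r)$. Hence, for $|p-y|=1$,
$$\vartheta_\psi=\big(\tfrac{p_3+y_3}2-t+\tfrac12g(x)\big)q_{E_g(x)}+O(d^2r^{-3}).$$
Likewise $|\vartheta_\psi|+|\nabla\vartheta_\psi|\le Cdr^{-2}$. For $d>r$ both bounds are immediate. Insert them in (4.2) and (4.3). Cells not over $D(x_0,2r)$ contribute $O(e^{-r/2})$, since only the terms $u_\psi$ change there. ∎

### 4.3. The two key estimates

**Proposition 4.4 (Flatness).** *There is $\eta\in(0,1/200]$ such that the following holds for large $z$. There are horizontally invariant events $\mathcal E_L$ with $\mathsf P(\mathcal E_L)\to1$, on which $\Gamma$ stays at distance at least $L^{5/2}$ from $\{|y_3|=H/2\}$. On $\mathcal E_L$ there is a random variable $\mathcal X\ge1$, with all moments bounded uniformly in $L$, such that for $r\ge\mathcal X$*
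$$\operatorname{osc}(0,r)\le r^{3\eta}.$$
*Moreover, for these $r$, the interface has at most $Cr^2$ cells over $D(0,r)$, and all of them satisfy $n_Q\le r^\eta$.*

Let $\|\cdot\|_q$ be the norm of $L^q(\mathsf P)$ restricted to $\mathcal E_L$. By (4.2) and Proposition 4.4, all moments of $T_x$ and $M_x$ are bounded.

**Proposition 4.5 (Stress).** *Theorem 2.1(a) holds. For every square $D$ of dyadic side $k\le L/1000$, every $|E|\le1$ and every $q<\infty$,*
$$\Big\|k^{-2}\sum_{x\in D}T_x(E)-\sigma E_{33}\Big\|_q\le C_zk^{-1/4}.$$

### 4.4. Proof of Theorem 2.1

Tightness follows from Proposition 4.4. Fix a sequence of $L$ along which the increments converge in law. Fix $g\in C_c^\infty$ with $\int g=0$. After rescaling we may assume that $g$ is supported in $[-1,1]^2$. Put $g_R=g(\cdot/R)$ and let $t$ be the reference height.

**Step 1: expansion.** Let $G_K$ be the event that $\operatorname{osc}(0,2R)\le R^{4\eta}$, and that $\Gamma$ has at most $KR^2$ cells over $D(0,2R)$, all with $n_Q\le R^{2\eta}$. For large $K$, the probability of $\mathcal E_L\setminus G_K$ decays faster than any power of $R$.

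Put $\tilde T_x(E)=T_x(E)-\sigma E_{33}$ and $E_x=R^{-2}E_g(x/R)$. On $G_K$, Lemma 4.3 gives
$$\log J_{g_R}=\sigma\langle\varphi,\Delta g\rangle_R-\frac\sigma2\int|\nabla g|^2+\mathcal R+o(1),\tag{4.4}$$
where
$$\mathcal R=\sum_x\Big[\tilde T_x(E_x)\big(\varphi_x-t+\tfrac12g_R(x)\big)+M_x(E_x)\Big].$$

**Step 2: the remainder.** Split a dyadic square of side $k\le R$ into squares of side about $\sqrt k$, and freeze $E_x$ on each of them. Proposition 4.5 shows that the sum of $\tilde T_x(E_x)$ over the square has $\|\cdot\|_8$-norm at most $C_zR^{-2}k^{2-1/8}$. The same holds with an extra factor $g_R(x)$.

Let $\varphi^j_x$ be the mean of $\varphi$ on the dyadic square of side $2^j$ containing $x$, and let $2^m\le R<2^{m+1}$. Write
$$\varphi_x-t=\sum_{j<m}(\varphi^j_x-\varphi^{j+1}_x)+(\varphi^m_x-t).$$
By Proposition 4.4, $\|\varphi_x^j-\varphi_x^{j+1}\|_8\le C_z2^{3\eta j}$. Hence
$$\mathcal R_j=\sum_x\tilde T_x(E_x)(\varphi^j_x-\varphi^{j+1}_x)\quad\text{satisfies}\quad\|\mathcal R_j\|_4\le C_z2^{-j/10}.$$
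The term containing $\varphi^m_x-t+\frac12g_R(x)$ has norm at most $C_zR^{-1/10}$. In particular $\|\mathcal R\|_4\le C_z$.

Each $\mathcal R_j$, and also $\sum_x M_x(E_x)$, has the form $R^{-2}\sum_xZ_x(E_g(x/R))$. Here $Z$ is a field with bounded moments, which does not depend on $R$ and whose law is invariant under a fixed sublattice. Pass to a further subsequence along which all these fields converge in law. Since $\int E_g=0$, the mean ergodic theorem shows that each such term vanishes in the iterated limit. Thus
$$\lim_{R\to\infty}\limsup_{L\to\infty}\|\mathcal R\|_2=0.\tag{4.5}$$

Apply (4.4) to $g$ and to $-g$, and use $\mathsf EJ\le2$. Together with the bound on $\|\mathcal R\|_4$, and Proposition 4.4 outside $G_K$, this gives
$$\limsup_{L\to\infty}\|\langle\varphi,\Delta g\rangle_R\|_4\le C_z.\tag{4.6}$$
The bound is uniform in $R$ and in $g$ from a bounded subset of $C^{10}$.

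**Step 3: uniform integrability.** The main term in Lemma 4.3 is linear in $g$, except for one summand bounded by $C_zK$. Hence $J_{g_R}^2\le e^{C_zK}J_{2g_R}$ on $G_K$, and $\mathsf E[J_{g_R}^2;G_K]$ is bounded.

Up to $o(1)$, the quantity $\mathsf E[J_{g_R};G_K^c]$ is the $\mu_L$-probability that the pulled-back configuration violates $G_K$. The contours of that configuration are the contours of the original one with respect to a deformed grid.

Suppose $\mathcal X\le R$. A cell over $D(0,3R)$ at vertical distance $k\ge R^{4\eta}/4$ from $t$ is then at distance at least $k/2$ from $\Gamma$. By Proposition 4.1(iii), with probability $1-o(1)$ no such cell meets a large deformed contour. The expected number of all cells over $D(0,3R)$ that meet one is at most $CR^2$. The particle numbers are also controlled by (iii). So
$$\mathsf E[J_{g_R};G_K^c]\le C/K+o(1).$$

Thus $J_{g_R}$ is uniformly integrable in the iterated limit. Replace $g$ by $\lambda g$, and combine Lemma 4.2 with (4.4) and (4.5). Every limit in law $Z$ of $\langle\varphi,\Delta g\rangle_R$ satisfies
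$$\mathbb Ee^{\lambda\sigma Z}=\exp\Big(\frac{\lambda^2\sigma}2\int|\nabla g|^2\Big)\qquad\text{for all }\lambda\in\mathbb R .$$
So $Z$ is centred Gaussian with variance $\sigma^{-1}\int|\nabla g|^2$.

**Step 4: general test functions.** Fix a smooth radial $\rho$, supported in the unit disc, with $\int\rho=1$ and $\int|x|^2\rho=0$. Put $\rho_r=r^{-2}\rho(\cdot/r)$. Then
$$\rho_r-\rho_{2r}=\Delta\big[\gamma(\cdot/r)\big],\tag{4.7}$$
where $\gamma$ is smooth, is supported in the disc of radius 2, and has $\int\gamma=0$.

Let $\int f=0$. Then $f-\rho_{2^m}*f=\Delta g^{(m)}$, with $g^{(m)}\in C_c^\infty$ of mean zero. Also $(\rho_{2^j}-\rho_{2^{j+1}})*f$ is $2^{-j}$ times the Laplacian of a test function of scale $C2^j$.

Under the limit law, (4.6) therefore bounds the $L^4$-norm of $\langle\varphi,\rho_{2^m}*f\rangle_R$ by $C_z2^{-m}$, uniformly in $R$. The telescoping sum has no term at infinity, by Proposition 4.4. Since $\int|\nabla g^{(m)}|^2\to\int f(-\Delta)^{-1}f$, part (b) follows.

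**Step 5: the width.** The limit field has stationary increments and grows sublinearly. So it has a spectral measure $\Lambda$ on $[-\pi,\pi]^2\setminus\{0\}$. The second moments in (b) bound the $\Lambda$-mass of every dyadic annulus. They also show that the dilates of $\Lambda$ converge vaguely on $\mathbb R^2\setminus\{0\}$ to $dp/(4\pi^2\sigma|p|^2)$. Hence
$$\Lambda(2^{-j-1}<|p|\le2^{-j})\to\frac{\log2}{2\pi\sigma}.$$

The expectation in (c) equals $\int(1-F_R)\,d\Lambda$, where $F_R$ is the squared modulus of the Fourier transform of the uniform distribution on the box. Since $1-F_R\le CR^2|p|^2$ and $F_R\le CR^{-2}|p|^{-2}$, it equals $\Lambda(|p|>1/R)+O(1)$. This proves (c). ∎

## 5. Properties of the Weights

We prove Proposition 4.1.

**Step 1: factorisation.** The *collar* consists of the cells outside $\Gamma$ within distance 4 of a good cell adjacent to $\Gamma$. Prescribing $\Gamma$ forces the collar to be full in $\Omega^+$ and void in $\Omega^-$. The only other condition outside $\Gamma$ is the absence of further large contours. We drop it for now. Step 5 shows that this costs a factor $1+O(e^{-L})$.

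Suppose an $A$-point and a $B$-point conflict across $\partial\Gamma$. A good cell lies between them, so the cell of the $B$-point is full and contains a conflict of its own. Such pairs can therefore be ignored. Integrating out the $B$-points in $\Gamma$ gives $e^{-z|S_\psi\cap\Gamma|}$, and the regions $\Omega^\pm$ contribute independent factors.

Extend the system in $\Omega^+$ by declaring all other cells occupied by $A$. Extend the system in $\Omega^-$ by declaring all other cells occupied by $B$. Cells beyond $|y_3|=H+2$ do not interact and are treated in the same way.

**Step 2: polymers.** Colour each cell $A$, $B$ or *empty*. Adjacent occupied cells have the same colour. A *polymer* is a component of the 2-neighbourhood of the empty cells, together with its colouring. Any two cells that can conflict lie in one polymer. Relative to the weight $\kappa$ per cell, a polymer $\gamma$ has weight
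$$\varrho_\psi(\gamma)=(e^{z/512}-1)^{-\#\{\text{empty cells}\}}\ \mathbb E\prod_{B\text{-cells }Q}\frac{e^{z|Q\setminus S_\psi|}-1}{e^{z/512}-1}\ \le\ e^{-cz\#\gamma}.\tag{5.1}$$
The expectation is over nonempty Poisson samples in the $A$-cells. It is the probability that there is no conflict, so it is symmetric in the two colours.

A small polymer can thus be removed by exchanging colours in some of its interior components. We record it with the colour of its outer boundary normalised to that of the phase.

In either extended system the constrained cells form large connected sets without the minority colour. They cannot meet a small polymer whose outer boundary has the minority colour. Configurations without large polymers therefore correspond bijectively to families of pairwise non-adjacent small polymers, each of which satisfies the constraints by itself. Call these polymers *allowed*, and let $\Xi^\pm$ be their partition functions.

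If large polymers are present, the small ones are still allowed, for the same reason. By (5.1) such configurations contribute at most $e^{-L}\Xi^\pm$. In the same way, $Z^{++}$ is given by the partition function $\Xi$ of all small polymers compatible with the lids.

**Step 3: cluster expansion.** We use the following consequence of [KP86]. Suppose that polymer weights are bounded by $e^{-b\#\gamma}$, with $b$ large. For every finite set of polymers, the logarithm of the partition function is the sum of $a(\mathcal C)\prod_{\gamma\in\mathcal C}\varrho(\gamma)$ over the clusters $\mathcal C$ formed from that set. The coefficients $a(\mathcal C)$ depend only on adjacency, and
$$\sum_{\mathcal C\text{ with union }X}|a(\mathcal C)|\prod_{\gamma\in\mathcal C}e^{-b\#\gamma}\le e^{-b\#X/2}.$$

In $\log(\Xi^+\Xi^-/\Xi)$ a cluster appears with the factor
$$1_{\text{allowed in }+}+1_{\text{allowed in }-}-1 .$$
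This vanishes for clusters at distance more than 10 from $\Gamma$. Clusters reaching from $\Gamma$ to a lid are negligible. This proves (i).

**Step 4: variation.** Apply Lemma A.1 to each cell of $\Gamma$ in (4.1), and to each factor in (5.1). The polymer weight becomes $\varrho_{\rm id}(\gamma)$, plus a linear functional of $\vartheta_\psi$ of norm at most $e^{-cz\#\gamma}$, plus an error at most $e^{-cz\#\gamma}s^{3/2}$. Here $s$ bounds $|\vartheta_\psi|+|\nabla\vartheta_\psi|$ near $\gamma$. Polynomial factors in $z$ and $\#\gamma$ have been absorbed by decreasing $c$.

The product rule gives the same expansion for $u_\psi(X,\Gamma)$. Distribute its linear part equally among the cells of $\Gamma$ within distance 10 of $X$. This proves (ii).

**Step 5: defects.** Call a cell outside $\Gamma$ *defective* if it contains a point at distance between $1/32$ and $1/2$ from $A$. Such a cell either belongs to a polymer, or is an $A$-cell with an empty subcube of side $1/64$.

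A given family of polymers is present with probability at most the product of their weights. Given the polymers, the other cells are independent. So $m$ given cells are all defective with probability at most $e^{-czm}$.

For any grid as in (iii), the centre of a void cell adjacent to a full one is a point of the above kind. A contour of diameter $k$ outside $\Gamma$ therefore produces a chain of at least $ck$ defective cells with bounded steps. Counting chains proves the first claim of (iii), and the claim left open in Step 1.

Finally, given the other points, those counted by $n_Q$ have density at most $e^{Cz}$ with respect to Poisson points conditioned on the statuses. This proves the second claim of (iii). ∎

## 6. Almost Minimality

### 6.1. Comparison with modified interfaces

Subdivide the cells into cubes of small side $\delta$, and take $z$ large depending on $\delta$. The constants $c,C$ do not depend on $\delta$. Let $F$ be the union of $\Omega^+$ and of the $\delta$-cubes in $\Gamma$ that contain an $A$-point. Define the *layer*
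$$Y=\{y\notin F:\operatorname{dist}(y,F)\le1\}\subset\Gamma .$$
Within distance 5 of each bad cell there is a void cell of the same contour contained in $Y$. Hence $|Y\cap\gamma|\ge c\,\#\gamma$ for every contour $\gamma$.

Let $W(F)$ be the total weight of the interfaces with a given $F$. By (4.1) it is the product of $e^{\sum u}$, of the conditional expectation of $e^{-z|\Sigma\setminus F|}$, and of one local factor in $[\frac12,2]$ per cell. By Lemma A.1, the sets $\Sigma\setminus F$ and $Y$ differ by volume at most $C\delta$ in each cell. Hence
$$\log W(F)=-z|Y|+O(\delta z\,\#\Gamma).\tag{6.1}$$
Suppose that two interfaces have the same cells outside a set $\mathcal D$, with the same $F$ on them. Coupling their points outside $\mathcal D$ gives
$$\log W(F)-\log W(F')=-z(|Y|-|Y'|)+O(\delta z\,\#\mathcal D).\tag{6.2}$$

A *box* $U$ is a union of cells of the form (base)$\times$(interval). The base is $\mathbb T$ or a square of side at most $L/10$. Let $U^*$ be the 20-neighbourhood of $U$. Let $\tilde F$ be either $F\cup U$ or $F\setminus U$, and let $\tilde Y$ be its layer. We consider only cases in which the bad cells of $\tilde F$ lie in $\{|y_3|\le H/2\}$.

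**Lemma 6.1.** *For every box, both choices of $\tilde F$ and every $P\ge1$, the inequality*
$$|Y\cap U^*|\le(1+C\delta)|\tilde Y\cap U^*|+P\tag{6.3}$$
*fails with probability at most $Ce^{-P}\big(\mathsf P(\Gamma\cap U^*\ne\emptyset)+e^{-L}\big)$.*

*Proof.* We may assume that $\Gamma$ comes within distance 5 of $U$, since otherwise (6.3) is trivial. Put $a=|Y\cap U^*|$ and $\tilde a=|\tilde Y\cap U^*|$, so that $|Y|-|\tilde Y|=a-\tilde a$.

Let $\gamma_i$ be the small contours of $\tilde F$. Erase them, and fill all good full cells completely. The result $F'$ comes from an interface $\Gamma'$, and $|Y'|\le|\tilde Y|-c\sum\#\gamma_i$.

Let $\mathcal D$ consist of the $\gamma_i$ and of the cells within distance 5 of $U$ that are bad for $F$ or for $\tilde F$. Then $\#\mathcal D\le\sum\#\gamma_i+C(a+\tilde a)$. The number $m$ of cells of $\Gamma'$ within distance 6 of $U$ is at most $C\tilde a$. For small $\delta$, (6.2) gives
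$$W(F)\,e^{z(a-\tilde a)-C\delta z(a+\tilde a)}\le W(F')\,2^{-m}e^{-\delta z\#\mathcal D}.\tag{6.4}$$

We claim that every component of $\mathcal D$ touches one of these $m$ cells, or is large, or contains a fixed corner cell of $U$. Consider a component that does not touch $\Gamma'$. If it contains a cell of $\Gamma$, it contains a whole contour of $\Gamma$ and is large. Otherwise it is a single $\gamma_i$, all of whose cells are good for $F$, with the status opposite to the filling of $U$. In that case badness for $\tilde F$ propagates along the whole of $\partial U$, and reaches the corner.

Given $F'$ and $\mathcal D$, there are at most $\exp(C\delta^{-3}\#\mathcal D)$ choices of $F$. Summing over connected sets, the total of the right side of (6.4) for a given $F'$ is at most $CW(F')$. If $m=0$, then $\mathcal D$ has a large component, and the total is at most $e^{-L}W(F')$. Sum over $F'$ and apply Markov's inequality. ∎

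We draw two global conclusions. First, remove from $F$ everything above the level $-H/2+5$. This shows that $\#\Gamma\le CL^2$ except with probability $Ce^{-L}$. In particular $\mathsf E\#\Gamma\le CL^2$.

Second, suppose that two $\Gamma$-free horizontal layers of thickness 100 have the same status and enclose a part of $\Gamma$. Filling the region between them with that status violates (6.3) for $P=cL$. So with probability $1-o(1)$ there is no such layer between two parts of $\Gamma$, and $\Gamma$ has vertical extent at most $CL^2$.

Let $\mathcal E_L$ be the event that the vertical extent is at most $CL^2$, and that $\Gamma$ stays at distance at least $L^{5/2}$ from $\{|y_3|=H/2\}$. Since $w$ is invariant under vertical shifts, $\mathsf P(\mathcal E_L)\to1$.

### 6.2. Geometric consequences

A maximal vertical segment in $Y$ is *upright* if it starts at $F$ and its upper end is not at $F$. It has length at least 1. A vertical line passing upwards from $\Omega^+$ to $\Omega^-$ contains such a segment in between. Remove from $Y$ the lowest unit length of each upright segment, and call the rest $Y^e$.

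Let $N(U)$ be the number of cells of $\Gamma$ in $U$, and put
$$\Theta(U)=\int_{\partial\Sigma\cap U}|\nu-e_3| .$$
We claim that
$$\Theta(U)\le C\delta^{1/2}N(U)+CN(U)^{5/6}|Y^e\cap U^*|^{1/6}.\tag{6.5}$$

Let $y\in\partial\Sigma$, with $\beta=|\nu-e_3|\ge C\delta^{1/2}$. The ball of radius $1-2\delta$ about $y$ misses $F$. The unit ball about $y-\nu\in A$ lies in $F\cup Y$. Take a vertical line within distance $c\beta^2$ of the midpoint $y-\nu/2$, and the segment of $Y$ on it that passes through both balls.

If this segment is upright, it runs at least from the bottom of the first ball to the top of the second. The length of that part is at least
$$\sqrt{3+\nu_3^2}-\nu_3-C(c\beta^2+\delta)\ge1+\beta^2/8 .$$
If it is not upright, it lies entirely in $Y^e$. In either case $Y^e$ has volume at least $c\beta^6$ within distance 3 of $y$. The area bound of Lemma A.1 and Hölder's inequality now give (6.5).

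In the rest of this section we assume (6.3), with one value of $P$, for all boxes that occur. Let $s(U)$ be the number of cells of $\Gamma$ within distance 30 of $\partial U$. Let $b^\pm(U)$ and $l^\pm(U)$ be the areas of the horizontal and of the lateral part of $\partial U\cap\Omega^\pm$. Away from $\Gamma$, the layer created by the modification has unit thickness and lies along these parts. Hence, for either sign,
$$cN(U)\le|Y\cap U^*|\le(1+C\delta)\,b^\pm(U)+C\big(l^\pm(U)+s(U)\big)+P.\tag{6.6}$$

**Lemma 6.2.** *(a) A cube of side $k$ centred at a cell of $\Gamma$, with $CP\le k\le L/10$, contains at least $ck^2$ cells of $\Gamma$.*

*(b) If $\operatorname{osc}(x,2r)\le h$ and $P\le h\le r$, then over $D(x,r)$ we have*
$$N\le Cr^2,\qquad\Theta\le C(\delta+h/r)^{1/6}r^2.$$
*Over the whole torus, $N\le CL^2$ and $\Theta\le C\delta^{1/6}L^2$, provided $P\le\delta L^2$.*

*Proof.* (a) On the surface of a cube $U$, the sets $\Omega^+$ and $\Omega^-$ are separated by $\Gamma$. By isoperimetry one of them has area at most $Cs(U)^2$. So $N(U)\le C(s(U)^2+P)$. Since contours are connected and large, $N(U)\ge ck$. For $k\ge CP$ we obtain $s(U)\ge c\sqrt{N(U)}$, so $\sqrt{N(U)}$ grows at least linearly in $k$.

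(b) Apply (6.6) to the box over $D(x,r)$ that extends 40 beyond $\Gamma$ at both ends. Every vertical line contains an upright segment, so $|Y^e\cap U^*|\le C(\delta r^2+hr+P)$. On the torus there is no lateral term. Now use (6.5). ∎

The next lemma says that a high point of the interface has a wide plateau nearby.

**Lemma 6.3.** *Given $\theta\in(0,1)$ and $K_1\ge1$, there is $K$ such that the following holds when $\delta\le1/K$ and $\min(h,L)/P$ is large enough. Suppose that $\operatorname{osc}(x,2Kh)\le h$, and that $\Gamma$ has a cell over $x$ at height $y_*$. Then there are $x'\in D(x,2Kh)$ and $\lambda\ge y_*-\theta h$ such that the slice of $\Sigma$ at height $\lambda$ covers a fraction at least $1-\theta$ of $D(x',K_1h)$.*

*The same holds for the complement of $\Sigma$, with $\lambda\le y_*+\theta h$.*

*Proof.* Suppose that the first claim fails. Take boxes $U_0\supset\dots\supset U_{39}$ with a common top face, lying 40 above $\Gamma$. Their bottoms rise in equal steps from $y_*-\theta h$ to $y_*-\theta h/2$. Their bases shrink in equal steps from $D(x,Kh)$ to $D(x,Kh/2)$. If $2Kh\ge\bar r$, all bases are $\mathbb T$. Put $N_j=N(U_j)$. Constants $C'$ may depend on $\theta$.

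We have $|\Omega^+\cap U_j|\le ChN_j$. By averaging, some box $U$ between $U_{j+1}$ and $U_j$ has $s(U)\le C'N_j/h$ and $l^+(U)\le C'N_j/K$. Every vertical line counted by $b^+(U)$ contains an upright segment in $U$. So (6.6) gives $|Y^e\cap U^*|\le C'N_j/K+P$, and (6.5) gives
$$\Theta(U_{j+1})\le C'K^{-1/6}(N_j+KP).$$

Cover the base of $U_{j+2}$ by squares $D(x',K_1h)$ with bounded overlap. By assumption, each slice of $\Sigma$ misses a fraction $\theta$ of each square. The relative isoperimetric inequality, integrated over heights, yields
$$|\Sigma\cap U_{j+2}|\le C'K_1h\,\Theta(U_{j+1}).$$

By averaging again, some box between $U_{j+3}$ and $U_{j+2}$ has $b^++l^+\le C'|\Sigma\cap U_{j+2}|/h$ and $s\le C'N_j/h$. Now (6.6) gives
$$N_{j+3}\le C'K_1K^{-1/6}(N_j+KP).$$

After 13 iterations, $N_{39}\le(C'K_1)^{13}K^{-13/6}N_0+C(K)P$. But Lemma 6.2 gives $N_0\le C\min(Kh,L)^2$ and $N_{39}\ge c\min(\theta h,L)^2$. For large $K$ this is a contradiction.

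The second claim is proved in the same way, with boxes extending downwards and the other sign in (6.6). ∎

## 7. Flatness of the Interface

We prove Proposition 4.4. The constants are chosen in the following order:

- a small $\theta$, and a large $K_1$;
- the constant $K$ of Lemma 6.3 for the pair $(\theta,K_1/\theta)$;
- $\eta\le1/200$ with $(10^4K)^{2\eta}\le2$;
- a small $\delta$, and finally a large $z$.

**Step 1: simultaneous bounds.** Use the kernels $\rho_r$ of (4.7), but set $\rho_r=L^{-2}$ for $r\ge\bar r$. For large dyadic $r\le\bar r$ and $x\in(\mathbb Z/8)^2$, take the test function $g$ of scale $2r$ with
$$\Delta g=\rho_{r/2}(\cdot-x)-\rho_r(\cdot-x).$$
Take also $r$ times the difference of two such functions at neighbouring points, and the negatives of all these functions. We call them *listed*.

To a box, a cell or a listed function, assign its diameter plus its horizontal distance from the origin, and call this number $d$. Let $X\ge1$ be the least integer such that the following hold, each with $P=(X+d)^{\eta/10}$:

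- inequality (6.3), for all boxes;
- $n_Q\le P$, for all cells $Q$ of $\Gamma$;
- $\log J_g\le P$, for all listed $g$. At scales at least $\bar r$ we require this for $J_{g,t}$ and all integers $|t|\le H/2-2L$.

Since $\mathsf E\#\Gamma\le CL^2$, the sum of $\mathsf P(\Gamma\cap U^*\neq\emptyset)$ over the vertical translates of $U$ is at most $C(1+\operatorname{diam}U)^3$. Hence Lemma 6.1, Proposition 4.1(iii) and Lemma 4.2 give
$$\mathsf P(X>n)\le C_z\exp(-cn^{\eta/10}),$$
uniformly in $L$. We add to the definition of $\mathcal E_L$ the condition that $X\le L$ for every choice of origin. This preserves its stated properties.

**Step 2: approximate harmonicity.** Let $g$ be listed, of scale $r$ at $x$. Suppose $\operatorname{osc}(x,4r)\le h$ and $P\le h\le r$. By (4.2), the contribution of a cell $Q$ to the main term of Lemma 4.3 is
$$z\int_{\partial\Sigma\cap Q}\nu_3\,(y_3-t)\,\Delta g(y')+O\big(zr^{-2}(h\,\Theta(Q)+1+\delta h)\big).$$
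The integrals add up to $z\int\varphi\,\Delta g$. Use Lemma 6.2(b) and the bounds on $J$ for $g$ and $-g$. This gives
$$\Big|\int\varphi\,\Delta g\Big|\le Ch\big[(\delta+h/r)^{1/6}+P^2h^{-1/2}\big].\tag{7.1}$$

**Step 3: the worst square.** Put $\omega(x,r)=r^\eta(X+|x|+r)^\eta$. Let $o(x,r)=\min(\operatorname{osc}(x,r),r)$ for $r<\bar r$, and $o(x,\bar r)=\operatorname{osc}(x,\bar r)$. Let $M$ be the maximum of $o/\omega$ over grid points $x$ and integers $1\le r\le\bar r$, attained at $(x_0,r_0)$. We show that $M\le C_z$. Suppose that $M$ is large.

Put $h_0=o(x_0,r_0)$, $h=4h_0$ and $r_*=200(r_0+Kh)$. Assume first that $h_0\le r_0$. For $|x-x_0|\le r_*$, the choice of $\eta$ gives
$$M\omega(x,r)\le h(r):=2h_0\max\{(r/r_*)^\eta,(r/r_*)^{2\eta}\}.$$
For $r\ge h$ we have $h(r)<r$, and therefore $\operatorname{osc}(x,r)\le h(r)$. Also $h(r)\ge cMP^{10}$ for the objects of size comparable to $r$ at $x$.

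If $h_0>r_0$, then $r_0=\bar r$ and all oscillations are at most $h_0$. This is all that the next step needs.

**Step 4: small scales.** Let $r_1$ be dyadic and comparable to $K_1h$. Apply Lemma 6.3 to a cell of $\Gamma$ over $D(x_0,r_0)$, at height $y_*$. We obtain a square $D(x',K_1h/\theta)$ and a level $\lambda$.

By Lemma 6.2(b), at most a fraction $\theta$ of the vertical lines through this square meet a point of $\partial\Sigma$ with $\nu_3<0$. Any other line that meets $\Sigma$ at height $\lambda$ has $\varphi\ge\lambda$. So the mean of $\varphi$ on the square is at least $y_*-C\theta h$. The mean of $\varphi*\rho_{r_1}$ differs from it by at most $C\theta h$.

The second claim of Lemma 6.3 gives the opposite bound on another square. Therefore
$$h_0\le C\theta h_0+\operatorname*{osc}_{|x-x_0|\le r_*}\ \varphi*\rho_{r_1}(x).\tag{7.2}$$

**Step 5: large scales.** If $r_1\ge\bar r$, the last term in (7.2) vanishes. This covers the case $h_0>r_0$.

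Otherwise write $\varphi*\rho_{r_1}$ as a constant plus the sum of $\varphi*(\rho_{r/2}-\rho_r)$ over dyadic $r\in(r_1,\bar r]$. For $r\le r_*$, apply (7.1) to each term. For $r>r_*$, apply it to differences at neighbouring points, which gains a factor $Cr_*/r$. The oscillation in (7.2) is then at most
$$C\sum_{r}\min\Big(1,\frac{r_*}r\Big)h(r)\Big[\Big(\delta+\frac{h(r)}r\Big)^{1/6}+M^{-1/2}\Big]\le Ch_0\Big[K_1^{-1/6}+\frac{\delta^{1/6}+M^{-1/2}}\eta\Big].$$
With our choice of constants and $M$ large, (7.2) gives $h_0\le h_0/2$. This contradiction shows that $M\le C_z$.

It follows that $\operatorname{osc}(0,r)\le r^{3\eta}$ for $r\ge\mathcal X:=X+C_z$. The other two bounds follow from Lemma 6.2(b) and the definition of $X$. ∎

## 8. Surface Tension and Surface Stress

We prove Proposition 4.5. In this section implicit constants may depend on $z$.

**Step 1: fences.** Fix $100\le h\le k$. A *fence* is a fixed pattern of alternately full and void horizontal layers, with full cells below and void cells above. It is arranged so that its bad cells are those with $|y_3|\le h$.

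Suppose that an interface lies in $\{|y_3|\le h\}$ over a neighbourhood of a $k\times k$ square $D$, with $k<L/8$. Overwrite the statuses within horizontal distance 10 of $\partial D$ by the fence. Within distance 20, discard the old points and put one uniform point in each full cell of the new interface. No small contour is created, because all old bad cells in the affected zone are covered by the fence.

This operation involves $O(kh)$ cells, so it changes total weights by a factor $e^{O(kh)}$. The *inner part*, lying over $D$, is restricted only by two conditions: it lies in the slab, and its bad cells are connected to the fence. By Proposition 4.1(i), the weight is the product of an inner and an outer weight, up to a factor $e^{O(kh)}$. By Proposition 4.1(ii), the inner part determines $\sum_{x\in D}T_x(E)$ up to $O(kh)$. Let $\zeta(k,h)$ be the total inner weight.

Let $\mathbb T'$ be a nearly square torus with periods comparable to $k^2$. Let $\mathcal W(\mathbb T',h)$ be the total weight of its interfaces in $\{|y_3|\le h\}$. Pack $\mathbb T'$ with $k\times k$ squares, leaving area $O(k^3)$ uncovered. Put fences on all boundaries and on the uncovered part. This gives
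$$\log\mathcal W(\mathbb T',h)=k^{-2}|\mathbb T'|\log\zeta(k,h)+O(hk^3).\tag{8.1}$$

**Step 2: the surface tension.** Let $k$ be dyadic with $k^2\le\ell<4k^2$, and let $h$ be comparable to $k^{7\eta}$. On the square tori $\mathbb T_\ell$ and $\mathbb T_{2\ell}$, Proposition 4.4 shows that $\Gamma$ has vertical extent at most $h$ with probability at least $1/2$. By invariance under vertical shifts,
$$\log(Z^{+-}_\ell/Z^{++}_\ell)=\log\mathcal W(\mathbb T_\ell,h)+O(\log\ell),$$
and likewise for $2\ell$.

By (8.1), the free energies per unit area of these two tori differ by $O(h/k)$. This is summable over dyadic $\ell$. Hence $\sigma$ exists, and
$$\log\zeta(k,h)=-\sigma k^2+O(hk),\qquad\log\mathcal W(\mathbb T',h)=-\sigma|\mathbb T'|+O(hk^3).\tag{8.2}$$

Every interface has $|Y|\ge L^2$ and $|Y|\ge c\,\#\Gamma$, and a flat one has $|Y|=L^2$. So (6.1) gives $|\sigma/z-1|\le C\delta$, with an absolute constant, whenever $z$ is large depending on $\delta$. This proves Theorem 2.1(a).

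**Step 3: linear deformations.** Let $\ell=k^2$, and let $s$ be the multiple of $1/(8\ell)$ nearest to $k^{-2/3}$. It suffices to treat matrices $E$ whose horizontal block $E'$ is, up to sign, one of
$$\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad\begin{pmatrix}0&0\\0&1\end{pmatrix},\qquad\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Let $\psi=\operatorname{diag}(I+sE',\,1/\det(I+sE'))$. For pairs at unit distance, $\vartheta_\psi=sq_E+O(s^2)$.

The map $\psi$ carries the deformed model on $\mathbb T_\ell$ to the original model on a torus $\mathbb T'$. This torus has periods in $(\mathbb Z/8)^2$ and area $\ell^2(1-sE_{33}+O(s^2))$. Choose $H$ so that both heights are integers.

By Proposition 4.1(iii), given an interface in $\{|y_3|\le h\}$, the image configuration has its interface in $\{|y_3|\le2h\}$ with probability at least $1/2$. Hence, by Proposition 4.1(i) and (8.2),
$$w_\psi\big(\Gamma\subset\{|y_3|\le h\}\big)\le3\,\mathcal W(\mathbb T',2h)\le\exp\big(-\sigma\ell^2(1-sE_{33})+O(hk^3)\big).\tag{8.3}$$

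**Step 4: atypical stress in one square.** Let $\zeta'$ be the weight of the inner parts with all $n_Q\le k^{2\eta}$ and with stress at least $(\sigma E_{33}+\frac12k^{-1/4})k^2$. Tile $\mathbb T_\ell$ by $k^2$ such parts. The resulting interface has $O(h\ell^2)$ cells. By (4.3), the left side of (8.3) is therefore at least
$$(\zeta')^{k^2}\exp\Big(s\big(\sigma E_{33}+\tfrac12k^{-1/4}\big)\ell^2-O\big(hk^3+k^{4\eta}s^{3/2}h\ell^2\big)\Big).$$
Compare this with (8.3) and (8.2). Since $11\eta<1/12$, we obtain for large $k$
$$\zeta'/\zeta\le\exp\big(-ck^{13/12}+O(k^{1+11\eta})\big)\le\exp(-c'k^{13/12}).$$

**Step 5: the large torus.** Let $D$ be a square of side $k$ in $\mathbb T$. By Proposition 4.4, $\Gamma$ lies over a neighbourhood of $D$ in a slab $\{|y_3-t|\le h\}$ with $t\in\mathbb Z$, and satisfies $n_Q\le k^{2\eta}/2$ there. On $\mathcal E_L$, this fails with a probability that decays faster than any power of $k$.

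For each $t$, insert a fence at height $t$ and then replace the inner part by an arbitrary one. Each resulting interface arises for $O(h)$ values of $t$. By Step 1, the probability of such a flat configuration with
$$k^{-2}\sum_{x\in D}T_x(E)>\sigma E_{33}+k^{-1/4}$$
is at most $e^{O(kh)}\zeta'/\zeta$. This also decays faster than any power of $k$.

Apply the bound to $E$ and to $-E$. Since all moments of $T_x$ are bounded, Proposition 4.5 follows. ∎

## Appendix A. Unions of Balls

**Lemma A.1.** *The boundary of a locally finite union of balls of a common radius in $[1,2]$ has area at most $C$ in each cell.*

*Let $S$ be a union of unit balls, $n$ of whose centres lie within distance 3 of the cell $Q$. Suppose that $|\vartheta_\psi|+|\nabla\vartheta_\psi|\le s$ for pairs near $Q$ with $\frac12\le|p-y|\le2$. Then*
$$|S_\psi\cap Q|=|S\cap Q|-\int_{\partial S\cap Q}\vartheta_\psi(y-\nu,y)+O(n^2s^{3/2}).$$

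*Proof.* Join each boundary point to the centre of its ball. The resulting cones lie in distinct Voronoi cells, so they are disjoint. Their total volume is comparable to the area, and this proves the first claim.

For the second claim we may assume that $s$ is small. Let $p(y)$ be the centre nearest to $y$, and put
$$S'=\{y:|y-p(y)|+\vartheta_\psi(p(y),y)\le1\}.$$
A point $y$ of $S_\psi\setminus S'$ lies within $Cs$ of the unit spheres about $p(y)$ and about some other centre $q$.

Suppose $|q-p(y)|\ge\sqrt s$. Then $y$ lies within $C\sqrt s$ of the plane bisecting the two centres. A slab of width $b$ cuts area at most $Cb$ from a unit sphere, so these points have volume at most $Cn^2s^{3/2}$.

Suppose $|q-p(y)|<\sqrt s$. Then the inequality defining $S'$ fails at $y$ by at most $Cs^{3/2}$, so these points have volume at most $Cns^{3/2}$.

Finally compute $|S'\cap Q|-|S\cap Q|$ in polar coordinates in each Voronoi cell. In the direction $\nu$ from a centre $p$, the radius changes by $-\vartheta_\psi(p,p+\nu)+O(s^2)$. This gives the stated integral, except for directions in which the sphere is within $Cs$ of a face of $Q$ or of the Voronoi cell. Those directions have total area at most $Cn^2s$, and contribute $O(n^2s^2)$. ∎

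## Bibliography

[ABKM19] S. Adams, S. Buchholz, R. Kotecký, S. Müller, *Cauchy–Born rule from microscopic models with non-convex potentials*, arXiv:1910.13564.

[AKM16] S. Adams, R. Kotecký, S. Müller, *Strict convexity of the surface tension for non-convex potentials*, arXiv preprint (2016).

[Al72] W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95, 417–491 (1972).

[BCS26] S. Buchholz, C. Cotar, F. Schweiger, *Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field*, arXiv:2608.14526.

[BLPO79] J. Bricmont, J. L. Lebowitz, C. E. Pfister, E. Olivieri, *Non-translation invariant Gibbs states with coexisting phases I*, Comm. Math. Phys. 66, 1–20 (1979).

[BLS65] F. P. Buff, R. A. Lovett, F. H. Stillinger, *Interfacial density profile for fluids in the critical region*, Phys. Rev. Lett. 15, 621–623 (1965).

[CCK95] J. T. Chayes, L. Chayes, R. Kotecký, *The analysis of the Widom–Rowlinson model by stochastic geometric methods*, Comm. Math. Phys. 172, 551–569 (1995).

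[DG61] E. De Giorgi, *Frontiere orientate di misura minima*, Scuola Normale Superiore, Pisa (1961).

[Dob72] R. L. Dobrushin, *Gibbs state describing coexistence of phases for a three-dimensional Ising model*, Theory Probab. Appl. 17, 582–600 (1972).

[FS97] T. Funaki, H. Spohn, *Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model*, Comm. Math. Phys. 185, 1–36 (1997).

[FV17] S. Friedli, Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press (2017).

[HJKP19] F. den Hollander, S. Jansen, R. Kotecký, E. Pulvirenti, *The Widom–Rowlinson model: mesoscopic fluctuations for the critical droplet*, arXiv:1907.00453.

[KB49] J. G. Kirkwood, F. P. Buff, *The statistical mechanical theory of surface tension*, J. Chem. Phys. 17, 338–343 (1949).

[KP86] R. Kotecký, D. Preiss, *Cluster expansion for abstract polymer models*, Comm. Math. Phys. 103, 491–498 (1986).

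[LL26] B. Laslier, E. Lubetzky, *GFF for 3D Ising interfaces in three moves of Tetris*, arXiv:2611.16943.

[NS97] A. Naddaf, T. Spencer, *On homogenization and scaling limit of some gradient perturbations of a massless free field*, Comm. Math. Phys. 183, 55–84 (1997).

[Ri06] T. Richthammer, *Translation-invariance of two-dimensional Gibbsian systems of particles with internal degrees of freedom*, arXiv:math/0603140.

[Ru71] D. Ruelle, *Existence of a phase transition in a continuous classical system*, Phys. Rev. Lett. 27, 1040–1041 (1971).

[TZ72] D. G. Triezenberg, R. Zwanzig, *Fluctuation theory of surface tension*, Phys. Rev. Lett. 28, 1183–1185 (1972).

[WR70] B. Widom, J. S. Rowlinson, *New model for the study of liquid–vapor phase transitions*, J. Chem. Phys. 52, 1670–1684 (1970).

[Yo36] L. C. Young, *An inequality of the Hölder type, connected with Stieltjes integration*, Acta Math. 67, 251–282 (1936).
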